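\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\X}{{\mathsf X}}
\newcommand{\Ve}{V_{\rm eff}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title[Asymptotic stability and viscous motion of kinks]{\bf Asymptotic stability and viscous motion of kinks \\ in the NLS equation with competing nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A weak potential $\eps V$ pins the kink of the cubic--quintic nonlinear Schr\"odinger (NLS) equation near simple roots $s_0$ of an effective potential $\Ve$. Kevrekidis and Pelinovsky conjectured that the center of the kink obeys the viscous particle equation $\dot s = 2\eps \Ve(s)$, and they left open the asymptotic stability of the pinned kink. We solve both problems for exponentially decaying potentials and for perturbations in the energy space. Every solution near the kink orbit whose center stays in a fixed interval converges locally, up to a phase, to a single pinned kink. The viscous particle equation holds uniformly for all $t \geq 0$ on compact subsets of the basin of a simple stable root. The pinned kink is asymptotically stable if $\Ve'(s_0)<0$ and nonlinearly unstable if $\Ve'(s_0)>0$. We also prove asymptotic stability of the kink in the absence of the potential. The proofs use an explicit nonlocal correction to the momentum of the radiation, whose time derivative is a sum of squares at leading order.
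\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

When a focusing and a defocusing nonlinearity compete, the vacuum can coexist with a state of constant density. The interface between them is a kink; see \cite{Kat} for its role in models of quantum droplets. For the cubic--quintic NLS equation
\begin{equation}\label{NLS}
i\psi_t - \psi_{xx} + \eps V(x)\psi + \psi - 4|\psi|^2\psi + 3|\psi|^4\psi = 0, \quad x \in \R,
\end{equation}
with $\eps = 0$, its profile is $\phi_0(x) = [\frac12(1+\tanh x)]^{1/2}$. Holmer, Kevrekidis, and Pelinovsky \cite{HKP} proved that $\phi_0$ is orbitally stable.

The case of small $\eps>0$ was studied by Kevrekidis and Pelinovsky \cite{KP} in terms of
$$
\Ve(s) = \frac14 \int_\R V(x)\sech^2(x-s)\,dx .
$$
For $V \in H^1(\R)\cap L^1(\R)$, they showed that a simple root $s_0$ of $\Ve$ generates a stationary kink $\phi_\eps = \phi_0(\cdot-s_0) + \mathcal O_{H^2}(\eps)$. The operator
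$$
\mathcal L_+(\eps) = -\partial_x^2 + 1 - 12\phi_\eps^2 + 15\phi_\eps^4 + \eps V
$$
is strictly positive if $\Ve'(s_0)<0$ and has a negative eigenvalue if $\Ve'(s_0)>0$ \cite[Theorems 1 and 2]{KP}. In the second case they found an unstable eigenvalue $2\eps\Ve'(s_0) + \mathcal O(\eps^2)$ of the linearized flow. This led them to conjecture \cite[Remark 6]{KP} that the center of the kink follows
\begin{equation}\label{particle}
\frac{dS}{dt} = 2\eps\Ve(S).
\end{equation}
They posed two open problems: to justify (\ref{particle}) for all $t\geq 0$, and to prove that the energy-minimizing kink is asymptotically stable. Bengel \cite{Ben} justified an equation of the type (\ref{particle}) for the damped Lugiato--Lefever model. Equation (\ref{NLS}) is Hamiltonian, so any friction has to come from radiation.

Asymptotic stability is known for several related waves with the same density at both ends of the line. For dark and black solitons of the cubic equation it was proved in \cite{BGS,GS}, and a direct virial proof for gray solitons was given in \cite{HM}. Martel \cite{Mar} treated small bright solitons of the cubic--quintic equation by combining virial estimates with a Darboux transformation, in the spirit of \cite{KMM}. The kink is coupled to sound waves on its right and to a focusing medium on its left, and it does not belong to a family of finite-energy traveling waves. To our knowledge, its asymptotic stability has been open even for $\eps=0$.

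\subsection{Main results}

{\em We describe the nonlinear dynamics of kinks for all positive times.} We take $\eps\geq 0$ and assume that $V\in C^1(\R)$ is real, is not identically zero, and satisfies
\begin{equation}\label{decay}
|V(x)| + |V'(x)| \leq Ce^{-\kappa|x|} \quad \mbox{for some } \kappa\in(0,\tfrac12].
\end{equation}
This is stronger than the assumption in \cite{KP}, but it holds for all the examples computed there. The initial data are only required to have finite energy. Their distance from the orbit of $\phi_0$ is measured by $\delta$, where $\delta^2$ is the excess of the energy, computed with $\eps=0$, over that of $\phi_0$.

\medskip

\underline{First,} solutions with small $\delta$ and $\eps$ relax to stationary kinks (Theorem \ref{th-relax}). For $\eps=0$, this is the asymptotic stability of the orbit of $\phi_0$. For $\eps>0$, a solution whose center $s(t)$ stays in a fixed interval converges to a single pinned kink. The roots of $\Ve$ may be degenerate.

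\medskip

\underline{Second,} we justify (\ref{particle}) (Theorem \ref{th-particle}). If $S(0)=s(0)$ lies in a compact subset of the basin of a root with $\Ve'(s_0)<0$, then
$$
\sup_{t\geq 0}|s(t)-S(t)| \leq C\big(\delta\eps^{-1/2} + \eps^{1/4}\big),
$$
provided that the right-hand side is small. The scale $\delta\ll\eps^{1/2}$ is sharp.

\medskip

\underline{Third,} the kink $\phi_\eps$ is asymptotically stable if $\Ve'(s_0)<0$ (Theorem \ref{th-stable}). It attracts kinks placed at a distance of order one from $s_0$.

\medskip

\underline{Finally,} $\phi_\eps$ is nonlinearly unstable if $\Ve'(s_0)>0$ (Theorem \ref{th-unstable}).

\medskip

Convergence is understood uniformly on compact sets and up to a time-dependent phase.

The new ingredient is the identity in Lemma \ref{lem-identity}. Its sign gives the decay of radiation, and its exact constants give the coefficient in (\ref{particle}). Several other tools are borrowed. The completion of the square in the energy is due to Bogomol'nyi \cite{Bog}. The use of virial identities in factorized variables follows \cite{KMM,Mar}. The estimate on the vacuum side adapts \cite[Lemma 1 and Claim 1]{KMM}, and the localized hydrodynamic momentum on the other side is used as in \cite{BGS,HM}. The recovery of a gradient flow from a sharp energy--dissipation inequality is an idea familiar from \cite{SS}.

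\subsection{Organization of the paper}

Section \ref{sec-2} decomposes the solution near the kink orbit. Section \ref{sec-3} constructs the corrected momentum. Relaxation is proved in Section \ref{sec-4}, and the viscous particle equation in Section \ref{sec-5}. Section \ref{sec-6} treats stability and instability of the pinned kinks.

\section{Decomposition near the kink orbit}\label{sec-2}

We set $W(\rho)=\rho(1-\rho)^2$ and $r=\phi_0^2$, so that
\begin{equation}\label{r}
\phi_0'=(1-r)\phi_0, \qquad r'=2r(1-r), \qquad r''+2r'=4(1-r)r'.
\end{equation}
The energy
$$
E_\eps(\psi)=\int \left(|\psi_x|^2+W(|\psi|^2)+\eps V|\psi|^2\right)dx
$$
is considered on the set $\mathcal K$ of $\psi\in H^1_{\rm loc}(\R)$ with $E_0(\psi)<\infty$, $|\psi|\to0$ as $x\to-\infty$, and $|\psi|\to1$ as $x\to+\infty$. Expanding the square shows that
\begin{equation}\label{Bog}
d(\psi)^2 := \|\psi_x-(1-|\psi|^2)\psi\|_{L^2}^2 = E_0(\psi)-\tfrac12, \qquad \psi\in\mathcal K.
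\end{equation}

The Cauchy theory is standard; see \cite{Zhi} and the appendix of \cite{HKP} for $\eps=0$. If $\psi_0\in\mathcal K$, then $\psi_0+H^1\subset\mathcal K$ and $e^{-it\partial_x^2}\psi_0-\psi_0\in C(\R,H^1)$. The map $f\mapsto (W'(|\psi_0+f|^2)+\eps V)(\psi_0+f)$ is Lipschitz on bounded sets of $H^1$. Hence there is a unique local solution with $\psi-\psi_0$ continuous in $H^1$. It conserves $E_\eps$, depends continuously on $H^1$ perturbations of the data, and exists as long as $E_0(\psi)+\|\psi\|_{L^\infty}$ is bounded. If $\psi_0''\in L^2$, then $\psi-\psi_0$ is continuous in $H^2$ and $C^1$ in $L^2$. We differentiate functionals in time only for such data. The time-integrated estimates extend to $\mathcal K$ by mollifying $\psi_0$.

To define the center, we fix $Z\in C_c^\infty(-1,1)$ with $Z\geq0$ and $\int Z\phi_0'\,dx=\frac12$.

\begin{lemma}\label{lem-center}
If $\psi\in\mathcal K$ and $d=d(\psi)$ is sufficiently small, then there is a unique pair $(s,\gamma)\in\R\times(\R/2\pi\mathbb Z)$ such that
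\begin{equation}\label{center}
\int\psi(x+s)Z(x)\,dx=e^{i\gamma}\int\phi_0Z\,dx .
\end{equation}
The function $\Psi=e^{i\gamma}\bar\psi(\cdot+s)$ satisfies
\begin{equation}\label{coercive}
\||\Psi|-\phi_0\|_{H^1(\R)}+\|\Psi-\phi_0\|_{L^2(-\infty,0)}+\|\Psi'-\phi_0'\|_{L^2(\R)}\leq Cd .
\end{equation}
\end{lemma}

\begin{proof}
We first choose $(s,\gamma)$ so that $\Psi(0)=\phi_0(0)$. Let $w=\Psi'-(1-|\Psi|^2)\Psi$ and $u=|\Psi|-\phi_0$. Then $u(0)=0$ and, almost everywhere,
$$
u'=(1-3r-3\phi_0u-u^2)u+f, \qquad |f|\leq|w|.
$$
The function $1-3r$ tends exponentially to $1$ at $-\infty$ and to $-2$ at $+\infty$. As long as $|u|\leq\frac1{10}$, integration from $0$ in either direction gives $|u(x)|\leq C\int e^{-|x-z|/2}|w(z)|dz$. By continuity this holds on $\R$, and $\|u\|_{H^1}\leq Cd$.

The function $\tilde w=\Psi'-(1-r)\Psi$ now satisfies $\|\tilde w\|_{L^2}\leq Cd$, and
\begin{equation}\label{Duh}
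\Psi(x)-\phi_0(x)=\int_0^x\frac{\phi_0(x)}{\phi_0(z)}\tilde w(z)\,dz .
\end{equation}
The kernel is at most $Ce^{x-z}$ for $x\leq z\leq 0$ and is bounded for $0\leq z\leq x$. This controls the second term in (\ref{coercive}) and gives $|\Psi-\phi_0|\leq Cd\sqrt x$ for $x>0$. The third term is controlled by $\Psi'-\phi_0'=(1-r)(\Psi-\phi_0)+\tilde w$.

By these bounds and (\ref{Duh}), on every interval of length $2$ the function $\Psi$ is within $Cd$ of a unimodular multiple of $\phi_0$. Therefore $a(\sigma)=|\int\Psi(x+\sigma)Z\,dx|$ is within $Cd$ of $a_0(\sigma)=\int\phi_0(x+\sigma)Z\,dx$ on $\R$. Also, $a'=a_0'+\mathcal O(d)$ on $[-1,1]$. Since $a_0'>0$, the equation $a(\sigma)=a_0(0)$ has exactly one root, which is simple and of size $\mathcal O(d)$. Thus (\ref{center}) is achieved by changing $s$ and $\gamma$ by $\mathcal O(d)$, which preserves (\ref{coercive}).
\end{proof}

The next lemma is a weighted version of the Lyapunov--Schmidt reduction in \cite{KP}. We write
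$$
L_+=-\partial_x^2+1-12r+15r^2, \qquad L_-=-\partial_x^2+1-4r+3r^2 .
$$

\begin{lemma}\label{lem-profile}
Fix $\ell>0$. For small $\eps\geq0$ and $|s|\leq\ell$, there are real $\Phi(x;s)$ and $F(s)$ such that
\begin{equation}\label{profile}
-\Phi''+W'(\Phi^2)\Phi+\eps V(\cdot+s)\Phi=F(s)Z, \qquad \int(\Phi-\phi_0)Z\,dx=0,
\end{equation}
and
$$
\sum_{k\leq2}|\partial_x^k(\Phi-\phi_0)|+\sum_{k\leq1}|\partial_x^k\partial_s\Phi|\leq C\eps e^{-\kappa|x|}.
$$
Moreover, $\|F-2\eps\Ve\|_{C^k[-\ell,\ell]}\leq C_k\eps^2$ for every $k$.
\end{lemma}

\begin{proof}
Let $C^k_\kappa$ be the space of $C^k$ functions whose derivatives of order at most $k$ are $\mathcal O(e^{-\kappa|x|})$. Put $\Phi(x;s)=\phi_0(x)+\xi(x+s)$ and translate (\ref{profile}) by $s$. Then $s$ enters only through translates of $\phi_0$ and $Z$, so (\ref{profile}) defines a smooth map from $(\xi,F,s,\eps)\in C^2_\kappa\times\R^3$ to $C^0_\kappa\times\R$. Up to translation, its derivative in $(\xi,F)$ at $(0,0,s,0)$ is
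$$
(\xi,F)\mapsto\Big(L_+\xi-FZ,\int\xi Z\,dx\Big).
$$
Since $\kappa<1$, the operator $L_+:C^2_\kappa\to C^0_\kappa$ is Fredholm, with kernel and cokernel spanned by $\phi_0'$. The derivative is invertible because $\int Z\phi_0'\,dx\neq0$. The implicit function theorem gives $(\xi,F)$, smooth in $(s,\eps)$ and vanishing at $\eps=0$. This yields the bounds on $\Phi$. Differentiating (\ref{profile}) in $\eps$ at $\eps=0$ and testing against $\phi_0'$ gives $\frac12\partial_\eps F|_{\eps=0}=\int V(x+s)\phi_0\phi_0'\,dx=\Ve(s)$.
\end{proof}

Every zero $s_*$ of $F$ gives a stationary kink $\Phi(\cdot-s_*;s_*)$. Near a simple root $s_0$ of $\Ve$, and for small $\eps>0$, there is exactly one zero $s_\eps=s_0+\mathcal O(\eps)$. The corresponding kink is $\phi_\eps$, by local uniqueness in the reduction of \cite{KP}.

\medskip

Let $\psi$ solve (\ref{NLS}) with $\psi(0)=\psi_0\in\mathcal K$, and assume that
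$$
\mu:=\delta+\eps^{1/2}, \qquad \delta:=d(\psi_0),
$$
is small. While Lemma \ref{lem-center} applies, we have $|\psi|\leq2$, and conservation of energy gives $d(\psi(t))^2\leq\delta^2+C\eps$. By continuity, the solution is global and $d(\psi(t))\leq C\mu$ for all $t$. The parameters $s(t)$ and $\gamma(t)$ in (\ref{center}) are $C^1$ by the implicit function theorem.

{\em In all the lemmas below, $\mu$ is small and $t$ belongs to an interval $[0,T]$ on which $|s(t)|\leq\ell$.} If $\eps=0$, then $\Phi=\phi_0$, $F=0$, and no restriction on $s$ is needed. Constants may depend on $V$, $Z$, and $\ell$, but not on $\eps$, $\psi_0$, or $T$. We decompose
$$
\Psi(t,x):=e^{i\gamma(t)}\bar\psi(t,x+s(t))=\Phi(x;s(t))+h(t,x), \qquad h=h_1+ih_2,
$$
so that $\int hZ\,dx=0$ and
\begin{equation}\label{moving}
i\Psi_t=-\Psi_{xx}+\left[W'(|\Psi|^2)+\eps V(\cdot+s)-\dot\gamma\right]\Psi+i\dot s\Psi_x .
\end{equation}
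We use the notation
$$
\rho=|\Psi|^2, \quad R=\Phi^2, \quad \eta=\rho-R, \quad j={\rm Im}(\bar\Psi\Psi_x),
$$
$$
\|f\|_{(a)}^2=\int e^{-a|x|}(|f|^2+|f'|^2)dx, \qquad \|f\|_*^2=\int e^{-|x|}|f|^2dx,
$$
and
$$
\D=\|h\|_{(\kappa)}^2+F(s)^2.
$$
Lemmas \ref{lem-center} and \ref{lem-profile}, together with $j={\rm Im}(\bar\Psi w)$, imply
\begin{equation}\label{small}
\begin{gathered}
\|h\|_{H^1(-\infty,2)}+\|h_x\|_{L^2}+\|\eta\|_{H^1}+\|j\|_{L^2}+\D^{1/2}\lesssim\mu, \\
|h|\lesssim\min\{1,\mu(1+|x|)^{1/2}\}.
\end{gathered}
\end{equation}
Subtracting (\ref{profile}) from (\ref{moving}) gives
\begin{equation}\label{h-eq}
\begin{cases}
\partial_th_1=L_-h_2+\dot s\phi_0'+g_1,\\
\partial_th_2=-L_+h_1-FZ+\dot\gamma\phi_0+g_2,
\end{cases}
\end{equation}
where $g=g_1+ig_2$ satisfies
$$
|g|\lesssim(\eps+|h|)|h|+(|\dot s|+|\dot\gamma|)(\eps+|h|+|h_x|).
$$
Testing (\ref{h-eq}) against $Z$ and using (\ref{small}), we obtain
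\begin{equation}\label{mod}
|\dot s|+|\dot\gamma|\lesssim\|h\|_{(1)}+|F|, \qquad \|g\|_*\lesssim\mu\D^{1/2}, \qquad \Big|\frac{d}{dt}F(s)\Big|\lesssim\eps\D^{1/2}.
\end{equation}

\section{Monotonicity of the corrected momentum}\label{sec-3}

The linearized density and momentum are
$$
n=2\phi_0h_1, \qquad m=\phi_0h_2'-\phi_0'h_2=r\Big(\frac{h_2}{\phi_0}\Big)'.
$$
Expanding $|\Phi+h|^2$ and $j$ shows that
\begin{equation}\label{compare}
|\eta-n|+|\eta'-n'|+|j-m|\lesssim(\eps+|h|)(|h|+|h'|).
\end{equation}
We also introduce
$$
q=\frac12n'-(1-2r)n=\phi_0\phi_0'\Big(\frac{h_1}{\phi_0'}\Big)', \qquad
y=(2-\partial_x)^{-1}m=\int_x^\infty e^{2(x-z)}m(z)\,dz .
$$
Let $\X$ denote differentiation along the linear part of (\ref{h-eq}). That is, $g$ is omitted, and $F,\dot s,\dot\gamma$ are treated as arbitrary real constants. Finally, set
$$
Z_1=\phi_0'Z-\phi_0Z', \qquad \Theta(x)=\int_x^\infty(2-\partial_x)^{-1}Z_1\,dz .
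$$
We have $\Theta=0$ for $x\geq1$. Since $\int Z_1dx=1$, we also have $\Theta(-\infty)=\frac12$.

\begin{lemma}\label{lem-identity}
For $h\in C_c^\infty(\R)$, the functional
\begin{equation}\label{P0}
P_0:=2\int y(q+F\Theta)\,dx=\int\left[mn-4(1-r)yn+2F\Theta y\right]dx
\end{equation}
satisfies $\X P_0=2Q(y)+\frac14F^2$, where
\begin{equation}\label{Q}
Q(y):=\int\left[4(1-r)(y')^2+16r(1-r)^2y^2\right]dx .
\end{equation}
\end{lemma}

\begin{proof}
The two expressions in (\ref{P0}) agree because $2q=(2+\partial_x)n-4(1-r)n$. From (\ref{r}) we get $\phi_0L_-h_2=-m'$ and $\phi_0L_+h_1=-(q'-2rq)$. Hence
\begin{equation}\label{lin-1}
\X n=-2m'+\dot sr', \qquad \X m=r\Big(\frac{q'-2rq}{r}\Big)'+FZ_1=q''-2q'+FZ_1 .
\end{equation}
Since $\frac12r''=(1-2r)r'$, this implies
\begin{equation}\label{lin-2}
\X q=-(2+\partial_x)m'+4(1-r)m', \qquad \X y=-(q+F\Theta)' .
\end{equation}
Now $2\int(q+F\Theta)\X y\,dx=F^2\Theta(-\infty)^2=\frac14F^2$, and $\int y(2+\partial_x)m'dx=\int mm'dx=0$. The remaining term in $\X P_0$ is twice
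\begin{equation}\label{Q-alt}
\begin{aligned}
\int4(1-r)ym'\,dx&=\int4(1-r)y(2y'-y'')\,dx\\
&=\int\left[4(1-r)(y')^2+(4r'+2r'')y^2\right]dx=Q(y),
\end{aligned}
\end{equation}
where we used (\ref{r}) in the last step.
\end{proof}

Since $m=2y-y'$, we have for every $b>0$
\begin{equation}\label{Q-m}
\|m\|_{L^2(-b,b)}^2\leq C_bQ(y).
\end{equation}

The function $h$ need not be small as $x\to+\infty$, because the phase of $\Psi$ may drift there. We therefore split $P_0$ into a localized part and a part written in hydrodynamic variables. The next two lemmas treat these parts.

\begin{lemma}\label{lem-local}
Let $\omega$ be smooth with $|\omega^{(k)}|\lesssim1-r$ for $k\leq3$, and let $Y(x)=\int_{-\infty}^xy\,dz$. Let $\mathcal P$ be one of the functionals
$$
\int\omega mn\,dx, \quad \int\omega yn\,dx, \quad \int\omega Yq\,dx, \quad \int\omega y\,dx, \quad \int\omega n\,dx,
$$
where $\omega$ has compact support in the third case. Then $\mathcal P$, $\X\mathcal P$, and $Q(y)$ are continuous in $h$ for the norm $\|\cdot\|_{(1)}$. Along the solution, $\dot{\mathcal P}-\X\mathcal P$ is $\mathcal O(\mu\D)$ in the first three cases and $\mathcal O(\mu\D^{1/2})$ in the last two.
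\end{lemma}

\begin{proof}
We have $y=-\phi_0h_2+2(2-\partial_x)^{-1}(\phi_0^3h_2)$, and $\phi_0(z)\leq e^{z-x}\phi_0(x)$ for $z\geq x$. Convolution with $e^{-|x|}$ is bounded in $\|\cdot\|_*$. It follows that
$$
\|y/\phi_0\|_*+\|n/\phi_0\|_*\lesssim\|h\|_*, \qquad \|f/\phi_0\|_*\lesssim\|h\|_{(1)} \quad\mbox{for } f\in\{n',m,q,y'\},
$$
and $|Y|\lesssim\|h\|_*$ on compact sets. Also, $(1-r)\phi_0\lesssim e^{-|x|}$. This gives continuity of $\mathcal P$ and $Q$.

In $\X\mathcal P$ we insert (\ref{lin-1}) and (\ref{lin-2}). The terms of highest order are multiples of $\omega mm'$ and $\omega nn'''$, where $mm'=\frac12(m^2)'$ and $nn'''=\frac12(n^2)'''-\frac32((n')^2)'$. After integration by parts, only $n,n',m,y,y',Y$ remain, with coefficients $\mathcal O(1-r)$. Hence $\X\mathcal P$ is continuous.

Finally, $\dot{\mathcal P}-\X\mathcal P=\mathcal P'(h)g$. Each quadratic functional is bilinear in $(h_1,h_2)$ and contains at most one derivative, which can be moved off $g$. Thus $|\mathcal P'(h)g|\lesssim\|h\|_{(1)}\|g\|_*$. In the linear cases, $|\mathcal P'(h)g|\lesssim\|g\|_*$. We conclude by (\ref{mod}).
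\end{proof}

For $x\geq1$ we have $\rho\geq\frac12$, and we set $v=j/\rho$. Define
$$
\Lambda^0(x,\eta,p)=\frac{(p-\eta r'/r)^2}{4r}+(3r-2)\eta^2 .
$$
With subscripts denoting partial derivatives, evaluated at $p=\eta'$, define
\begin{align*}
B_\beta(\eta,v)=\int\big[&(\beta'r-\beta r')v^2+\beta'(2\eta'\Lambda^0_p+\eta\Lambda^0_\eta-\Lambda^0)\\
&+\beta''\eta\Lambda^0_p-\beta\Lambda^0_x+\dot s\beta r'v\big]dx .
\end{align*}

\begin{lemma}\label{lem-hydro}
Let $\beta$ be smooth, with $\beta=0$ for $x\leq1$ and $|\beta'|+|\beta''|\lesssim e^{-\kappa x}$. Then
\begin{equation}\label{hydro}
\frac{d}{dt}\int\beta v\eta\,dx=B_\beta(\eta,v)+\mathcal O(\mu\D).
\end{equation}
Moreover, $\X\int(\beta/r)mn\,dx=B_\beta(n,m/r)$ for $h\in C_c^\infty(\R)$.
\end{lemma}

\begin{proof}
Subtracting from $\rho_x^2/(4\rho)+W(\rho)$ its first-order Taylor polynomial at $(R,R')$ gives
$$
\Lambda(x,\eta,p)=\frac{(p-\eta R'/R)^2}{4(R+\eta)}+(3R-2)\eta^2+\eta^3 .
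$$
Since $Z=0$ for $x\geq1$, equations (\ref{profile}) and (\ref{moving}) yield in this region
$$
\eta_t=-2(\rho v)_x+\dot s(\rho_x-\partial_sR), \qquad
v_t=-\frac{d}{dx}\Big(v^2-\dot sv+\Lambda_\eta-\frac{d}{dx}\Lambda_p\Big).
$$
We integrate by parts and use $\eta'(\Lambda_\eta-\frac{d}{dx}\Lambda_p)=\frac{d}{dx}(\Lambda-\eta'\Lambda_p)-\Lambda_x$. This gives the exact identity
\begin{align*}
\frac{d}{dt}\int\beta v\eta\,dx=\int\big[&(\beta'(R+2\eta)-\beta R')v^2+\beta'(2\eta'\Lambda_p+\eta\Lambda_\eta-\Lambda)\\
&+\beta''\eta\Lambda_p-\beta\Lambda_x+\dot s(\beta R'-\beta\partial_sR-\beta'\eta)v\big]dx .
\end{align*}
Every term contains one of the factors $\beta',\beta'',R',R'',\partial_sR$. We have $\|\eta\|_{L^\infty}\lesssim\mu$, and $|\eta|+|\eta'|+|v|\lesssim|h|+|h'|$ pointwise. By Lemma \ref{lem-profile}, the integrand differs from that of $B_\beta$ by at most
$$
Ce^{-\kappa x}\left[\mu(|h|+|h'|)^2+\mu|\dot s|(|h|+|h'|)\right].
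$$
This proves (\ref{hydro}).

For $h\in C_c^\infty$ we have $\int\Lambda^0(x,n,n')dx=\langle L_+h_1,h_1\rangle_{L^2}$, so $\Lambda^0_\eta-\frac{d}{dx}\Lambda^0_p=L_+h_1/\phi_0$ at $\eta=n$. For $x\geq1$, the function $\tilde v=m/r$ therefore satisfies
$$
\X n=-2(r\tilde v)'+\dot sr', \qquad \X\tilde v=-\frac{d}{dx}\Big(\Lambda^0_\eta-\frac{d}{dx}\Lambda^0_p\Big).
$$
The same integration by parts gives the second assertion.
\end{proof}

We now fix a smooth $\beta$ with $\beta=0$ for $x\leq1$ and $\beta=1$ for $x\geq2$. The corrected momentum is
\begin{equation}\label{P}
P:=\int\beta v\eta\,dx+P_1, \qquad P_1:=\int\Big[\Big(1-\frac\beta r\Big)mn-4(1-r)yn+2F\Theta y\Big]dx .
\end{equation}

\begin{lemma}\label{lem-P}
We have $|P|\lesssim\mu^2$ and $\dot P=2Q(y)+\frac14F^2+\mathcal O(\mu\D)$.
\end{lemma}

\begin{proof}
The weights $1-\beta/r$, $1-r$, and $\Theta$ are admissible in Lemma \ref{lem-local}. The bound on $P$ follows from (\ref{small}). By Lemmas \ref{lem-local} and \ref{lem-hydro} and by (\ref{mod}),
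$$
\dot P=B_\beta(\eta,v)+\X P_1+\mathcal O(\mu\D).
$$
For this $\beta$, the coefficients of $B_\beta$ are $\mathcal O(e^{-2x})$. Hence (\ref{small}) and (\ref{compare}) give $B_\beta(\eta,v)=B_\beta(n,m/r)+\mathcal O(\mu\D)$. For $h\in C_c^\infty$, Lemmas \ref{lem-identity} and \ref{lem-hydro} give
$$
B_\beta(n,m/r)+\X P_1=2Q(y)+\tfrac14F^2 .
$$
Both sides are continuous in $\|\cdot\|_{(1)}$, so the equality extends to $h(t)$ by density.
\end{proof}

\section{Relaxation to stationary kinks}\label{sec-4}

Lemma \ref{lem-P} controls the force $F$ and the momentum near the kink. The following lemma controls the radiation away from the kink.

\begin{lemma}\label{lem-far}
There are a functional $M$ with $|M|\lesssim\mu^2$ and constants $b\geq2$ and $c,C>0$ such that
$$
\dot M\geq c\D-C\big(\|h\|_{H^1(-b,b)}^2+F^2\big).
$$
\end{lemma}

\begin{proof}
In this proof, $\mathcal R=\|h\|_{(1)}^2+F^2+\mu\D$.

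{\em The vacuum side.} For $x\leq-1$, we have
$$
ih_t=-h_{xx}+\left[W'(|h|^2)+\eps V(\cdot+s)-\dot\gamma\right]h+i\dot sh_x+f,
$$
where
$$
f=W'(|\Phi+h|^2)(\Phi+h)-W'(\Phi^2)\Phi-W'(|h|^2)h-\dot\gamma\Phi+i\dot s(\Phi'-\partial_s\Phi).
$$
Each monomial that survives in the first three terms contains both $\Phi$ and $h$ or $\bar h$. Hence $|f|\lesssim(e^x+\eps e^{\kappa x})(|h|+|\dot s|+|\dot\gamma|)$.

Choose a smooth $\zeta$ with $\zeta=e^{\kappa x/4}$ for $x\leq-2$ and $\zeta=0$ for $x\geq-1$. Set
$$
\alpha(x)=-\int_x^\infty\zeta^2, \qquad z=\zeta h, \qquad M_-=\int\alpha\,{\rm Im}(\bar hh_x)\,dx .
$$
The local momentum law gives
\begin{align*}
\dot M_-=\int\big[&2\alpha'|h_x|^2-\tfrac12\alpha'''|h|^2-2\alpha'(|h|^4-|h|^6)-\dot s\,{\rm Im}(\bar zz_x)\\
&-\eps\alpha V'(\cdot+s)|h|^2+{\rm Re}\,\big(\bar f(2\alpha h_x+\alpha'h)\big)\big]dx .
\end{align*}
The second line contributes $\mathcal O(\mathcal R)$ by (\ref{decay}) and (\ref{mod}). The first two terms contribute
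$$
2\|z_x\|_{L^2}^2+\int(\zeta\zeta''-(\zeta')^2)|h|^2dx,
$$
where the last integrand is supported in $[-2,-1]$. The term with $\dot s$ is $\mathcal O(\mu\D^{1/2}\|z_x\|_{L^2})$, because $\|z\|_{L^2}\lesssim\mu$.

For the focusing term we argue as in \cite{KMM}. Let $J=\int_{-\infty}^{-2}\zeta^2|h|^4dx=\int_{-\infty}^{-2}e^{-\kappa x/2}|z|^4dx$. Integration by parts gives
$$
\frac\kappa2J\leq4\int_{-\infty}^{-2}e^{-\kappa x/2}|z|^3|z_x|\,dx\leq4\|h\|_{L^\infty(-\infty,-2)}J^{1/2}\|z_x\|_{L^2},
$$
so $J\lesssim\mu^2\|z_x\|_{L^2}^2$. Thus $\dot M_-\geq\|z_x\|_{L^2}^2-C\mathcal R$. Since $z(-1)=0$, we have $|z(x)|^2\leq|x|\|z_x\|_{L^2}^2$, and therefore
$$
\int_{-\infty}^{-2}e^{\kappa x}(|h|^2+|h_x|^2)dx\lesssim\int_{-\infty}^{-2}e^{\kappa x/2}(|z|^2+|z_x|^2)dx\lesssim\|z_x\|_{L^2}^2 .
$$

{\em The side of nonzero density.} Choose a smooth $\tilde\beta$ with $\tilde\beta=0$ for $x\leq1$ and $\tilde\beta'=e^{-\kappa x}$ for $x\geq2$. Set $M_+=\int\tilde\beta v\eta\,dx$. The coefficients of $\Lambda^0$ converge to those of $\frac14p^2+\eta^2$ at the rate $e^{-2x}$. By Lemma \ref{lem-hydro},
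$$
\dot M_+=\int_2^\infty e^{-\kappa x}\Big(v^2+\eta^2+\frac34\eta_x^2-\frac\kappa2\eta\eta_x\Big)dx+\mathcal O(\mathcal R),
$$
and the quadratic form in parentheses is positive definite. Writing $\Psi=\sqrt\rho\,e^{i\theta}$ for $x\geq2$, we have
$$
h_x=e^{i\theta}\left[(\sqrt\rho-\Phi)_x+i\sqrt\rho\,v\right]+(e^{i\theta}-1)\Phi', \qquad \Phi|e^{i\theta}-1|\leq2|h| .
$$
Hence $|h_x|\lesssim|\eta|+|\eta_x|+|v|+(e^{-2x}+\eps)|h|$. We also have the weighted Poincar\'e inequality
$$
\int_2^\infty e^{-\kappa x}|h|^2dx\lesssim|h(2)|^2+\int_2^\infty e^{-\kappa x}|h_x|^2dx .
$$
It follows that $\dot M_+\geq c\int_2^\infty e^{-\kappa x}(|h|^2+|h_x|^2)dx-C\mathcal R$.

The sum $M=M_-+M_+$ satisfies $|M|\lesssim\mu^2$ and $\dot M\geq c\D-C\mathcal R$. Since $\kappa\leq\frac12$, we have $\|h\|_{(1)}^2\leq\|h\|_{H^1(-b,b)}^2+e^{-b/2}\D$. It remains to take $b$ large and $\mu$ small.
\end{proof}

The following theorem gives the long-time behavior near the kink orbit.

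\begin{theorem}\label{th-relax}
Assume (\ref{decay}) and fix $\ell>0$. There are $\mu_0,C>0$ such that the following holds for every $\eps\geq0$ and $\psi_0\in\mathcal K$ with $\mu=d(\psi_0)+\eps^{1/2}\leq\mu_0$. If $\eps=0$, or if $|s(t)|\leq\ell$ on $[0,T]$, then
\begin{equation}\label{integrated}
\int_0^T\left(\|h\|_{(\kappa)}^2+F(s)^2+\dot s^2+\dot\gamma^2\right)dt\leq C\mu^2 .
\end{equation}
Moreover, the following limits hold as $t\to+\infty$, uniformly on compact sets of $x$.
\begin{itemize}
\item[(a)] If $\eps=0$, then $e^{-i\gamma(t)}\psi(t,x+s(t))\to\phi_0(x)$.
\item[(b)] If $\eps>0$ and $|s(t)|\leq\ell$ for all $t\geq0$, then $s(t)$ converges to a zero $s_*$ of $F$, and $e^{-i\gamma(t)}\psi(t,x)$ converges to the stationary kink $\Phi(x-s_*;s_*)$.
\end{itemize}
In both cases, $\dot s(t)\to0$ and $\dot\gamma(t)\to0$.
\end{theorem}

\begin{proof}
Let $b$ be as in Lemma \ref{lem-far}. Choose $\omega\in C_c^\infty(\R)$ with $\omega\geq0$ and $\omega=1$ on $[-b,b]$. On this interval, $h$ is recovered from
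$$
(h_1/\phi_0')'=\frac{q}{\phi_0\phi_0'}, \qquad (h_2/\phi_0)'=\frac mr, \qquad \int hZ\,dx=0 .
$$
The last condition fixes both constants of integration, since $\int Z\phi_0'\,dx$ and $\int Z\phi_0\,dx$ are positive. With (\ref{Q-m}), we obtain
\begin{equation}\label{core}
\|h\|_{H^1(-b,b)}^2\lesssim\int\omega q^2dx+Q(y).
\end{equation}

To control $q$, let $K=-\int\omega Yq\,dx$. By (\ref{lin-2}), $\X Y=-q-F(\Theta-\frac12)$, and so
$$
\X K=\int\omega q\left[q+F(\Theta-\tfrac12)\right]dx+\int m\left[(\omega Y)''+2((1-2r)\omega Y)'\right]dx .
$$
Since $\|\omega Y\|_{H^2}\lesssim\D^{1/2}$, Lemma \ref{lem-local} and (\ref{Q-m}) give $|K|\lesssim\mu^2$ and
$$
\dot K\geq\frac12\int\omega q^2dx-C\left(F^2+\D^{1/2}Q(y)^{1/2}+\mu\D\right).
$$
For a large constant $A_1$, Lemma \ref{lem-far}, (\ref{core}), and Young's inequality yield
$$
\frac{d}{dt}(M+A_1K)\geq\frac c2\D-C\left(Q(y)+F^2+\mu\D\right).
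$$
We next choose $A_2$ large and then $\mu_0$ small. By Lemma \ref{lem-P},
$$
\frac{d}{dt}(M+A_1K+A_2P)\geq\frac c4\D .
$$
The functional on the left is $\mathcal O(\mu^2)$. Integration in time and (\ref{mod}) prove (\ref{integrated}).

In cases (a) and (b), $\D$ is integrable on $(0,\infty)$. For a nonnegative $\chi\in C_c^\infty(\R)$, the function $\int\chi|h|^2dx+F^2$ and its time derivative are both $\mathcal O(\D)$, by (\ref{h-eq}) and (\ref{mod}). Hence this function tends to zero. Since $h$ is bounded in $H^1_{\rm loc}$, it follows that $h\to0$ uniformly on compact sets. Testing (\ref{h-eq}) against $Z$ gives $\dot s,\dot\gamma\to0$. This proves (a).

For (b), note that $\Ve$ is real analytic. It is not identically zero, because the Fourier transform of $\sech^2$ has no real zeros. Hence $\sum_{k\leq k_0}|\Ve^{(k)}|>0$ on $[-\ell,\ell]$ for some $k_0$. By Lemma \ref{lem-profile}, the same holds for $F$ when $\eps>0$ is small, so $F$ has finitely many zeros in $[-\ell,\ell]$. As $s$ is continuous and $F(s(t))\to0$, the center converges to one of them.
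\end{proof}

\section{Justification of the viscous particle equation}\label{sec-5}

The constants in Lemma \ref{lem-P} fix the rate at which a moving kink radiates momentum. We compare this rate with the available energy.

\begin{lemma}\label{lem-L2}
If $|s(t)|\leq\ell$ on $[0,T]$ and $\mu$ is small, then
\begin{equation}\label{L2}
\int_0^T\left(\dot s-F(s)\right)^2dt\leq C\left(\delta^2+\eps^{3/2}\right).
\end{equation}
\end{lemma}

\begin{proof}
{\em Step 1: separation of the velocity in $Q$.} The Galilean mode $h=\frac i2x\phi_0$ has $m=\frac12r$ and
$$
y=y_*:=\tfrac14e^{2x}\log(1+e^{-2x}).
$$
Set $G=(1-r)(1+8y_*)$. This weight is admissible in Lemma \ref{lem-local}. By (\ref{r}), for $y=(2-\partial_x)^{-1}m$,
\begin{equation}\label{adjoint}
\int4(1-r)r'y\,dx=\int(r''+2r')y\,dx=\int r'm\,dx .
\end{equation}
In particular, $\int Gr'dx=\int(1-r)r'dx+\int rr'dx=1$. Let $Q(\cdot,\cdot)$ be the symmetric bilinear form of $Q$. Polarizing (\ref{Q-alt}) and using (\ref{adjoint}), we get
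$$
2Q(y,y_*)=\int4(1-r)\left(\tfrac12r'y+y_*m'\right)dx=-\frac12\int G'm\,dx .
$$
The equality of the outer terms extends from $h\in C_c^\infty$ to all $h$ with $\|h\|_{(1)}<\infty$. For the Galilean mode it gives $8Q(y_*)=\int Gr'dx=1$. Consequently,
\begin{equation}\label{split}
Q(y)=\frac18\sigma^2+Q(y-\sigma y_*), \qquad \sigma:=8Q(y,y_*)=-2\int G'm\,dx .
\end{equation}

Testing the first equation of (\ref{h-eq}) against $Z$ gives
$$
\dot s=-2\int(Z/\phi_0)'m\,dx+\mathcal O(\mu\D^{1/2}).
$$
The first term on the right equals $1$ for $m=\frac12r$. By (\ref{Q-m}) applied to $y-\sigma y_*$,
\begin{equation}\label{sigma}
|\dot s-\sigma|^2\lesssim Q(y-\sigma y_*)+\mu^2\D .
\end{equation}
On the other hand, by (\ref{lin-1}) and Lemma \ref{lem-local}, the functional $N=\int Gn\,dx$ satisfies $|N|\lesssim\D^{1/2}$ and $\dot N=\dot s-\sigma+\mathcal O(\mu\D^{1/2})$. Let $U(s)=-\int_0^sF$. Then Lemma \ref{lem-P}, (\ref{split}), and (\ref{sigma}) give
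\begin{equation}\label{square}
\begin{aligned}
\frac{d}{dt}\left(2P+U(s)+FN\right)&=4Q(y)+\tfrac12F^2-F\sigma+\mathcal O(\mu\D)\\
&=\tfrac12(\sigma-F)^2+4Q(y-\sigma y_*)+\mathcal O(\mu\D)\\
&\geq c(\dot s-F)^2-C\mu\D .
\end{aligned}
\end{equation}

{\em Step 2: the energy bounds the momentum.} We claim that
\begin{equation}\label{sound}
2|P|\leq d(\psi(t))^2+C\mu^3 .
\end{equation}
With $w=\Psi_x-(1-\rho)\Psi$, we have $\bar\Psi w=\hat q+ij$, where $\hat q=\frac12\rho_x-\rho(1-\rho)$. Let $\hat y=(2-\partial_x)^{-1}j$. Then $\|\hat y\|_{L^2}\leq\frac12\|j\|_{L^2}$, and
\begin{equation}\label{CS}
4\Big|\int\hat y\hat q\,dx\Big|\leq\int(\hat q^2+j^2)dx=\int\rho|w|^2dx\leq(1+C\mu)\,d(\psi(t))^2 .
\end{equation}
Since $\rho=r+\eta+\mathcal O_{H^1}(\eps)$ and $\eps\leq\mu^2$, we have $2\hat q=(2+\partial_x)\eta-4(1-r)\eta+\mathcal O_{L^2}(\mu^2)$. Therefore
$$
2\int\hat y\hat q\,dx=\int\frac\beta rj\eta\,dx+\int\Big[\Big(1-\frac\beta r\Big)j\eta-4(1-r)\hat y\eta\Big]dx+\mathcal O(\mu^3).
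$$
The first integral is $\int\beta v\eta\,dx+\mathcal O(\mu^3)$, because $j/r-v=v(\rho-r)/r$.

For the second integral we work in $L^2((1-r)dx)$. The operator $(2-\partial_x)^{-1}$ is bounded on this space, since $1-r(x)\leq e^{2(z-x)}(1-r(z))$ for $z\geq x$. By (\ref{small}) and (\ref{compare}), the functions $\eta,j,\hat y$ have norm $\mathcal O(\mu)$, and $\eta-n$, $j-m$, $\hat y-y$ have norm $\mathcal O(\mu^2)$. Also, $F\int\Theta y\,dx=\mathcal O(\eps\mu)$. The second integral thus equals $P_1+\mathcal O(\mu^3)$. We conclude that $P=2\int\hat y\hat q\,dx+\mathcal O(\mu^3)$, and (\ref{sound}) follows from (\ref{CS}).

{\em Step 3: conservation of energy.} We have
$$
\int V|\psi|^2dx=\int V(x+s)r\,dx+\mathcal O(\mu), \qquad \frac{d}{ds}\int V(x+s)r\,dx=-2\Ve(s).
$$
By (\ref{Bog}) and Lemma \ref{lem-profile},
$$
d(\psi(T))^2+U(s(T))-U(s(0))=\delta^2+\mathcal O(\mu^3).
$$
We integrate (\ref{square}) over $[0,T]$. We use this identity, (\ref{sound}) at $t=0$ and $t=T$, the bound $|FN|\lesssim\mu^3$, and (\ref{integrated}). The result is
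$$
c\int_0^T(\dot s-F)^2dt\leq2\delta^2+C\mu^3,
$$
which implies (\ref{L2}).
\end{proof}

The bound (\ref{L2}) does not depend on $T$. This allows us to compare the two trajectories for all times.

\begin{theorem}\label{th-particle}
Assume (\ref{decay}). Let $I$ be a compact interval and let $\tau_0\in(0,\infty]$. If $\tau_0=\infty$, assume that $I$ contains exactly one root $s_0$ of $\Ve$ and that $\Ve'(s_0)<0$. There are $c_0,C>0$ such that, if $\eps>0$ and $\psi_0\in\mathcal K$ satisfy
$$
\vartheta:=d(\psi_0)\eps^{-1/2}+\eps^{1/4}\leq c_0, \qquad s(0)\in I,
$$
then the solution $S$ of (\ref{particle}) with $S(0)=s(0)$ satisfies
$$
|s(t)-S(t)|+\big\||\psi(t)|-\phi_0(\cdot-S(t))\big\|_{H^1}\leq C\vartheta \quad\mbox{for all } 0\leq t<\tau_0/\eps .
$$
\end{theorem}

\begin{proof}
We use the slow time $\tau=\eps t$. Choose $\ell$ so that $|S|\leq\ell-1$ for all $\tau<\tau_0$ and $S(0)\in I$. Note that $\mu\leq\vartheta$. Let $\xi=s-S$. As long as $|\xi|\leq1$, Lemmas \ref{lem-profile} and \ref{lem-L2} give
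$$
\frac{d\xi}{d\tau}=2\Ve'(S)\xi+\mathcal O(\xi^2+\eps)+f, \qquad f=\frac{\dot s-F(s)}{\eps}, \qquad \int f^2d\tau\lesssim\vartheta^2 .
$$
Uniformly for $S(0)\in I$, we have
$$
\exp\Big(\int_{\tau_1}^{\tau_2}2\Ve'(S)\,d\tau\Big)\leq Ce^{-c(\tau_2-\tau_1)}, \qquad 0\leq\tau_1\leq\tau_2<\tau_0 .
$$
This is immediate if $\tau_0<\infty$. If $\tau_0=\infty$, then after a bounded slow time $S$ enters, and never leaves, a neighborhood of $s_0$ on which $2\Ve'\leq-c$. By Duhamel's formula and the Cauchy--Schwarz inequality,
$$
\sup_{[0,\tau]}|\xi|\leq C\Big(\vartheta+\sup_{[0,\tau]}\xi^2\Big).
$$
Since $\xi(0)=0$, a continuity argument gives $|\xi|\leq2C\vartheta<1$ on $[0,\tau_0)$ if $c_0$ is small. The $H^1$ bound follows from (\ref{coercive}).
\end{proof}

\begin{remark}
The scale $d(\psi_0)\ll\eps^{1/2}$ cannot be enlarged. Take $\psi_0=\phi_0(\cdot-s_1)$ with $\Ve(s_1)\neq0$. By Theorem \ref{th-particle}, the center moves a distance of order one along (\ref{particle}) during the time $1/\eps$. The function $\bar\psi(1/\eps-t)$ also solves (\ref{NLS}) and has initial defect $d\leq C\eps^{1/2}$, but its center travels the same path backwards. We do not claim that the exponent $\frac14$ is optimal.
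\end{remark}

\begin{remark}
The confinement assumed in Theorem \ref{th-relax}(b) follows from a sign condition. Suppose that $s_-<s_+$, $\Ve(s_-)>0>\Ve(s_+)$, and $s(0)\in[s_-,s_+]$. To leave $[s_--1,s_++1]$, the center must cross a fixed interval adjacent to $s_-$ or $s_+$ against the force. Such a crossing requires $\int(\dot s-F)^2dt\geq-4\int F\dot s\,dt\geq c\eps$. This contradicts (\ref{L2}) if $\vartheta$ is small. All such solutions therefore converge to pinned kinks, whatever the number and multiplicity of the roots in $[s_-,s_+]$.
\end{remark}

\section{Nonlinear stability and instability of the pinned kinks}\label{sec-6}

Let $s_0$ be a simple root of $\Ve$. Let $I$ be a compact interval that contains $s_0$ in its interior and contains no other root. For small $\eps>0$, the only zero of $F$ in $I$ is $s_\eps$.

The kink $\phi_\eps$ is positive. On $[s_0-1,\infty)$ this follows from its closeness to $\phi_0(\cdot-s_0)$. On $(-\infty,s_0-1]$ it follows from the maximum principle, since $W'(\phi_\eps^2)+\eps V>0$ there. We measure the distance from $\psi\in\mathcal K$ to the circle $\{e^{i\gamma}\phi_\eps\}$ by
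$$
\Delta(\psi)^2=\||\psi|-\phi_\eps\|_{H^1}^2+\int\left(|\psi_x|^2-(|\psi|_x)^2\right)dx .
$$
The last integrand equals $|\psi|^2\theta_x^2$ wherever $\psi=|\psi|e^{i\theta}\neq0$.

\begin{theorem}\label{th-stable}
Assume (\ref{decay}) and $\Ve'(s_0)<0$. There are $\eps_0,c_1>0$ such that the following holds for every $\eps\in(0,\eps_0)$.
\begin{itemize}
\item[(a)] If $\psi_0\in\mathcal K$, $d(\psi_0)\leq c_1\eps^{1/2}$, and $s(0)\in I$, then $s(t)\to s_\eps$ and $e^{-i\gamma(t)}\psi(t)\to\phi_\eps$ uniformly on compact sets as $t\to+\infty$.
\item[(b)] There are $c_\eps,C_\eps>0$ such that every $\psi_0\in\mathcal K$ with $\Delta(\psi_0)\leq c_\eps$ satisfies the assumptions of {\rm (a)}, and $\Delta(\psi(t))\leq C_\eps\Delta(\psi_0)$ for all $t$.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{th-particle} with $\tau_0=\infty$, the center stays within $C\vartheta$ of $S(t)$, and $S(t)\to s_0$. Theorem \ref{th-relax}(b) applies and gives a zero $s_*$ of $F$ with $|s_*-s_0|\leq C\vartheta$. For small $c_1$ and $\eps_0$, we have $s_*\in I$, so $s_*=s_\eps$. This proves (a).

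For (b), let $u=|\psi|-\phi_\eps$. Since $\phi_\eps$ is a critical point of $E_\eps$, we have for $\|u\|_{L^\infty}\leq1$
\begin{align*}
E_\eps(\psi)-E_\eps(\phi_\eps)={}&\langle\mathcal L_+(\eps)u,u\rangle+\int\left(|\psi_x|^2-(|\psi|_x)^2\right)dx\\
&+\mathcal O(\|u\|_{L^\infty}\|u\|_{L^2}^2).
\end{align*}
The operator $\mathcal L_+(\eps)$ is strictly positive by \cite[Theorem 2]{KP}. For fixed $\eps$ and small $\|u\|_{L^\infty}$, the right-hand side is therefore comparable to $\Delta(\psi)^2$. Conservation of energy and continuity of $\|u(t)\|_{L^\infty}$ give the stated bound. As $\Delta(\psi_0)\to0$, (\ref{Bog}) shows that $d(\psi_0)\to d(\phi_\eps)=\mathcal O(\eps)$. By (\ref{coercive}), $|s(0)-s_0|\lesssim\eps+d(\psi_0)+\Delta(\psi_0)$. Hence the assumptions of (a) hold if $\eps_0$ and $c_\eps$ are small.
\end{proof}

For the opposite sign of $\Ve'(s_0)$, the relaxation theorem forces solutions to leave the pinned kink.

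\begin{theorem}\label{th-unstable}
Assume (\ref{decay}) and $\Ve'(s_0)>0$. There are $\mu_1,c>0$ such that, if $\eps>0$ and $\psi_0\in\mathcal K$ satisfy
$$
d(\psi_0)+\eps^{1/2}\leq\mu_1, \qquad E_\eps(\psi_0)<E_\eps(\phi_\eps),
$$
then $s(t)\notin I$ and $\||\psi(t)|-\phi_\eps\|_{L^\infty}\geq c$ for some $t\geq0$. For every small $\eps>0$, such data exist with $\|\psi_0-\phi_\eps\|_{H^2}$ arbitrarily small.
\end{theorem}

\begin{proof}
Suppose that $s(t)\in I$ for all $t\geq0$. By Theorem \ref{th-relax}(b), $e^{-i\gamma(t)}\psi(t)\to\phi_\eps$ locally uniformly. The derivatives are bounded in $L^2$, so they converge weakly. We apply weak lower semicontinuity, Fatou's lemma, and dominated convergence to the three terms of the energy. This gives $E_\eps(\phi_\eps)\leq E_\eps(\psi_0)$, a contradiction. At a time when $s(t)\notin I$, the lower bound follows from (\ref{coercive}) if $\mu_1$ is small.

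By \cite[Theorem 2]{KP}, $\mathcal L_+(\eps)$ has a real eigenfunction $\chi\in H^2$ with a negative eigenvalue. For small $a\neq0$,
$$
E_\eps(\phi_\eps+a\chi)-E_\eps(\phi_\eps)=a^2\langle\mathcal L_+(\eps)\chi,\chi\rangle+\mathcal O(a^3)<0,
$$
so $\psi_0=\phi_\eps+a\chi$ has the required properties.
\end{proof}

\end{document}
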